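\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ho}{\mathcal{H}}
\newcommand{\Df}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Dense conjugacy classes of conservative homeomorphisms]{On the existence of dense conjugacy classes of conservative homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $n\geq 3$, the group of conservative homeomorphisms of the cube fixing the boundary has a dense conjugacy class. The group of orientation-preserving conservative homeomorphisms of $\Sp^n$ has one if and only if $n$ is even and at least $4$. This contrasts with the case of surfaces, where the corresponding question of B\'eguin, Crovisier and Le Roux has a negative answer. As a consequence, we obtain a zero-one law for the topological properties of generic conservative homeomorphisms. We also show that an infinite fundamental group is always an obstruction.
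\end{abstract}

\maketitle

\section{Introduction}

Suppose that a dynamical system is observed with finite precision, and in an unknown system of coordinates. Can the observation tell us anything about the system? The answer is no if the system has a dense conjugacy class, since in suitable coordinates it imitates every other system as closely as one wishes. For area-preserving homeomorphisms of the disc or of the sphere this never happens, because the area gives rise to conjugacy invariants that are stable under perturbation. The purpose of this paper is to show that this rigidity disappears in higher dimensions, where a typical conservative homeomorphism of the cube imitates all the others.

\subsection{General set-up}

We write $I^n=[0,1]^n$ and denote by $\lambda$ the Lebesgue measure. A homeomorphism is \emph{conservative} if it preserves the reference measure, which is $\lambda$ on the cube and the normalised volume on a closed Riemannian manifold. We consider the following groups:
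\begin{itemize}
\item $\Ho$, the conservative homeomorphisms of $I^n$ which fix $\partial I^n$ pointwise;
\item $\Ho_+(\Sp^n)$, the orientation-preserving conservative homeomorphisms of the round sphere;
\item $\Ho_0(M)$, the conservative homeomorphisms of a closed connected Riemannian manifold $M$ which are isotopic to the identity.
\end{itemize}
They carry the topology of the distance $d(f,g)=\max_x\dist(f(x),g(x))$, for which they are Polish groups. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

We denote by $\Ho_c\subset\Ho$ the subgroup of homeomorphisms equal to the identity near $\partial I^n$. It is dense: conjugate $f\in\Ho$ by a homothety of ratio slightly less than $1$ about the centre of the cube, and extend by the identity.

\subsection{The Rokhlin property}

\begin{definition}
A topological group has the \emph{Rokhlin property} if one of its conjugacy classes is dense.
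\end{definition}

By Baire's theorem, a Polish group $G$ has this property if and only if, for any two nonempty open sets $\mathcal U,\mathcal V\subset G$, some element of $\mathcal U$ is conjugate to some element of $\mathcal V$. In that case the conjugacy class of a generic element is dense. The name comes from the group of automorphisms of a Lebesgue space, for which the property follows from Rokhlin's lemma.

\subsection{Main results}

The generic properties of conservative homeomorphisms have been studied one at a time since the work of J.~Oxtoby and S.~Ulam \cite{ou}; see \cite{ap,gui} for surveys and \cite{gl} for the shadowing property. Our main result concerns all of them at once.

\begin{theorem}\label{th:main}
For every $n\geq3$, the group $\Ho$ has the Rokhlin property.
\end{theorem}

For homeomorphisms which are not required to preserve a measure, E.~Glasner and B.~Weiss \cite{gw} proved the Rokhlin property for the Cantor set, for the Hilbert cube and, in the orientation-preserving case, for even-dimensional spheres. We refer to \cite{mal} for recent work in that setting. On spheres, the mechanism is to shrink one homeomorphism into a small ball near a fixed point of another. A conservative change of coordinates cannot do this.

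F.~B\'eguin, S.~Crovisier and F.~Le Roux asked whether an area-preserving homeomorphism of a surface can have a dense conjugacy class (see \cite{sey,lsv}). On the disc it cannot, because some of the quasimorphisms of J.-M.~Gambaudo and \'E.~Ghys \cite{gg} are $C^0$-continuous, as shown by M.~Entov, L.~Polterovich and P.~Py \cite{epp}. On the sphere it cannot either, by S.~Seyfaddini's solution of the displaced discs problem \cite{sey}. Further obstructions were found by F.~Le Roux, S.~Seyfaddini and C.~Viterbo \cite{lsv}. To our knowledge, the question was open for balls in every dimension $n\geq3$ and for spheres in every even dimension $n\geq4$. Theorem~\ref{th:main} completes the answer for spheres.

\begin{corollary}\label{cor:sphere}
The group $\Ho_+(\Sp^n)$ has the Rokhlin property if and only if $n$ is even and $n\geq4$.
\end{corollary}

A zero-one law for the \emph{ergodic} properties of conservative homeomorphisms is known. It combines a theorem of E.~Glasner and J.~King \cite{gk} with S.~Alpern's transfer theorem (see \cite{ap,gui}). It says nothing about properties of topological dynamics, such as shadowing. Applying \cite[Theorem 8.46]{kec} to the action by conjugation, we obtain a law which covers these too.

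\begin{corollary}
Let $G$ be $\Ho$ with $n\geq3$, or $\Ho_+(\Sp^n)$ with $n\geq4$ even. If a conjugacy-invariant property defines a Borel subset of $G$, or more generally a subset with the Baire property, then either this property or its negation is generic. Every continuous conjugacy-invariant function on $G$ is constant.
\end{corollary}

Some assumption on the topology of the phase space is needed in every dimension.

\begin{theorem}\label{th:pi1}
If $M$ is a closed connected Riemannian manifold of dimension $n\geq3$ with infinite fundamental group, then $\Ho_0(M)$ does not have the Rokhlin property.
\end{theorem}

\subsection{Reading guide}

Let us recall the method by which P.-A.~Guih\'eneuf and T.~Lefeuvre \cite{gl} proved that shadowing is generic. They read the dynamics on a dyadic subdivision. Then they use conservative homeomorphisms to spread small cubes along thin neighbourhoods of arcs through prescribed points, so as to force Markovian intersections. We use this device in the same way for Theorem~\ref{th:pi1}. For Theorem~\ref{th:main} we also use a dyadic subdivision and thin neighbourhoods of arcs, but these neighbourhoods must \emph{avoid} each other, which is possible from dimension $3$ on. Given $f_1,f_2\in\Ho$, we proceed as follows.
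\begin{enumerate}
\item We perturb each $f_i$ so that it has two periodic orbits of the same period. One visits every cube of a fine subdivision. The other lies in a corner of $I^n$, where $f_i$ is a standard rotation.
\item We join the two orbits by an arc with disjoint iterates, and we pull the large orbit into the corner along these iterates. This is a conjugacy, and it alters the standard rotation near only one point of the small orbit.
\item We glue the two resulting systems along their corners, so that they share this orbit. The glued system can be viewed in two systems of coordinates. In the $i$-th one it is close to $f_i$, and the shared orbit is equidistributed.
\item We put almost all the mass near the shared orbit. The resulting invariant measure is close to $\lambda$ in both systems of coordinates, so that small corrections turn it into $\lambda$.
\end{enumerate}
The gluing in step (3) adapts the idea of \cite{gw}. Changing the invariant measure and then straightening it, as in step (4), goes back to \cite{ou}. The use of thin tubes to remove volume obstructions in dimension at least $3$ also appears in A.~Fathi's proof of simplicity \cite{fat}.

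Section 2 collects the tools, Section 3 proves Theorem~\ref{th:main}, and Section 4 proves Corollary~\ref{cor:sphere} and Theorem~\ref{th:pi1}. Section 5 contains some remarks.

\section{Toolbox}

From now on $n\geq3$, unless otherwise stated.

\subsection{Perturbation lemmas}

We need two classical statements. For the first, see \cite[Chapter 2]{ap} or \cite[Lemma 2.1]{gl}.

\begin{lemma}[Extension of finite maps]\label{lem:ext}
Let $(y_i)$ and $(y_i')$ be two finite families of distinct interior points of $I^n$, with $\dist(y_i,y_i')<\varepsilon$ for all $i$. Then there is $\varphi\in\Ho_c$ such that $\varphi(y_i)=y_i'$ for all $i$ and $d(\varphi,\Id)<\varepsilon$.
\end{lemma}

We will also push points along paths. Given a path in the interior of the cube or in a Riemannian manifold, there is a conservative isotopy, supported in any given neighbourhood of the path, which moves its first endpoint along it to the second, up to homotopy. It is obtained by composing flows of compactly supported divergence-free vector fields.

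The second statement is a special case of \cite[Lemma 2.3]{gl}; it is proved in \cite{df} and in \cite{gui}. A \emph{box} is a product of compact intervals.

\begin{lemma}[Local modification]\label{lem:modif}
Let $K$ and $K'$ be boxes in $\R^n$. Let $e$ be a conservative orientation-preserving embedding of a neighbourhood of $K$ into $\R^n$, such that $K\cup e(K)$ lies in the interior of $K'$. Then there is a conservative homeomorphism of $\R^n$ equal to $e$ on $K$ and to the identity outside $K'$.
\end{lemma}

In particular, a conservative orientation-preserving germ fixing a point is the germ of a conservative homeomorphism supported in an arbitrarily small neighbourhood of that point.

\subsection{Dyadic subdivisions and good measures}

Let $\Df_m$ be the subdivision of $I^n$ into $2^{nm}$ cubes of side $2^{-m}$, and let $\chi_m=\sqrt n\,2^{-m}$ be their diameter. The next result is Lax's theorem \cite{lax}, in its cyclic form (see \cite{ap,gui}).

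\begin{theorem}[Lax, Alpern]\label{th:lax}
Let $f\in\Ho$ and $\varepsilon>0$. For every large enough $m$, there is a cyclic permutation $\hat f$ of the centres of the cubes of $\Df_m$ such that $\dist(f(x),\hat f(x))<\varepsilon$ for every centre $x$.
\end{theorem}

A finite Borel measure on a box is \emph{good} if it has no atoms, has full support, and vanishes on the boundary.

\begin{theorem}[Oxtoby--Ulam \cite{ou}]\label{th:ou}
Two good measures of the same total mass on a box are images of each other by a homeomorphism which is the identity on the boundary.
\end{theorem}

\subsection{Markovian intersections}

An elementary form of the Markovian intersections of \cite{gl,zg} is enough for us. The \emph{horizontal faces} of a box $S=S'\times[c,c']\subset\R^{n-1}\times\R$ are $S'\times\{c\}$ and $S'\times\{c'\}$. A \emph{crossing} of $S$ is a path in $S$ which joins them.

\begin{definition}\label{def:markov}
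A continuous map $g$ \emph{stretches} a box $B$ \emph{across} $S$ if $g(B)\subset\operatorname{int}(S')\times\R$, and $g$ sends one horizontal face of $B$ into $\{x_n<c\}$ and the other into $\{x_n>c'\}$.
\end{definition}

This condition is $C^0$-open. When it holds, the image of any crossing of $B$ contains a crossing of $S$.

\subsection{Arcs with disjoint iterates}

Fix an integer $L\geq2$. A point $x$ is \emph{short} for $f$ if $f^j(x)=x$ for some $0<j<L$. Short points form a closed set, and having none in a given compact set is an open condition on $f$.

\begin{lemma}\label{lem:short}
Let $f\in\Ho_c$, let $\Gamma$ be a finite union of segments in the interior of $I^n$, and let $K$ be a compact set such that $\Gamma\cap K$ contains no short point of $f$. Then there is $\varphi\in\Ho_c$, arbitrarily close to $\Id$ and equal to $\Id$ on $K$, such that $\Gamma$ contains no short point of $f\varphi$.
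\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma'\cup\Gamma''$, where $\Gamma'$ is a finite union of segments disjoint from $K$, and $\Gamma''$ is compact and contains no short point. By openness, it suffices to treat $\Gamma'$. We remove the periods $j=1,\dots,L-1$ in turn, taking each perturbation small enough to preserve what has already been obtained.

Suppose that $\Gamma'$ contains no point of period less than $j$. Cut it into finitely many segments $s$, each with a compact neighbourhood $O_s\subset\operatorname{int}(I^n)\setminus K$ such that $f^i(O_s)\cap O_s=\emptyset$ for $0<i<j$. These conditions are open, so we may treat one segment at a time.

Choose orthonormal coordinates $(r,y)\in\R\times\R^{n-1}$ in which $s=[0,\ell]\times\{0\}$, and let $Y(r)$ be the $y$-coordinate of $f^{-j}(r,0)$. As $n-1\geq2$, we can approximate $Y$ uniformly by a piecewise affine map $\widetilde Y:[0,\ell]\to\R^{n-1}\setminus\{0\}$. Then $v=Y-\widetilde Y$ is as small as we wish, and $v(r)\neq Y(r)$ for all $r\in[0,\ell]$. Extend $v$ to a small continuous map on $\R$, supported in a slightly larger interval.

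Take divergence-free vector fields $X_1,\dots,X_{n-1}$ on $\R^{n-1}$, supported in a small ball and equal to the coordinate vector fields near $0$. Let $\tau_w$ be the time-one map of $\sum w_iX_i$, so that $\tau_w(0)=w$ for small $w$. The map
\[\varphi(r,y)=\big(r,\tau_{v(r)}(y)\big)\]
is a conservative homeomorphism, close to $\Id$ and supported in $O_s$. For $x=(r,0)\in s$ we have $(f\varphi)^j(x)=f^j(\varphi(x))$. This point differs from $x$, because $\varphi(x)=(r,v(r))\neq f^{-j}(x)$.
\end{proof}

Recall that a compact set $X\subset\R^n$ of topological dimension at most $n-2$ has empty interior and separates no connected open set \cite[Theorem IV.4]{hw}. Hence any path with endpoints outside $X$ can be uniformly approximated by paths with the same endpoints which avoid $X$.

\begin{lemma}\label{lem:arc}
Let $f\in\Ho$, and let $\Omega\subset\operatorname{int}(I^n)$ be a connected open set without short points. Let $q,x\in\Omega$ satisfy $f^j(\{q,x\})\cap\{q,x\}=\emptyset$ for $0<j<L$. Then $q$ and $x$ are joined by a path in $\Omega$ whose image $\gamma$ satisfies $f^j(\gamma)\cap\gamma=\emptyset$ for $0<j<L$.
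\end{lemma}

\begin{proof}
The paths $c:[0,1]\to\Omega$ from $q$ to $x$ form a nonempty Baire space for the uniform topology. Fix $0<j<L$ and two disjoint closed intervals $A,B\subset[0,1]$ with rational endpoints. The condition
\begin{equation}\label{eq:disj}
c(A)\cap f^j(c(B))=\emptyset
\end{equation}
is open, and we claim that it is dense.

Any path can be approximated by a polygonal path $c$ which avoids $f^{-j}(q)$ and $f^{-j}(x)$. Then $X=f^j(c(B))$ is compact, has dimension at most $1\leq n-2$, and contains neither $q$ nor $x$. Let $c'$ be a path from $q$ to $x$ which is close to $c$ and avoids $X$. Let $\theta:[0,1]\to[0,1]$ be continuous, equal to $1$ on $A$ and to $0$ on $B$. The path $\theta c'+(1-\theta)c$ satisfies \eqref{eq:disj}, which proves the claim.

A generic path therefore satisfies $c(r)\neq f^j(c(r'))$ for all $r\neq r'$ and all $0<j<L$. The same holds for $r=r'$, since $\Omega$ has no short point.
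\end{proof}

\section{Proof of the main theorem}

We first describe the model placed in the corner. Fix $m\geq1$. Set $L=2^{nm}$, and let $C_0=[0,2^{-m}]^n$ be the corner cube of $\Df_m$. Let $Q=[-1,1]^{n-1}\times[-1,1]$, with coordinates $(z,t)$.

A \emph{corner chart} of order $m$ is a homeomorphism $\kappa:Q\to I^n$ such that:
\begin{itemize}
\item $\kappa(\{t\leq 3/4\})=C_0$;
\item $\kappa(\{t\leq 1/2\})=[0,\rho]^n$ for some $\rho<2^{-m-1}$;
\item on $\{t\leq1/2\}$, the pull-back of $\lambda$ is a constant multiple of $dz\,dt$.
\end{itemize}
Such a chart exists for every $0<\rho<2^{-m-1}$. Indeed, the sets $\{x\in I^n:\|x\|_\infty=r\}$, for $\rho\leq r\leq 1$, are parallel $(n-1)$-discs, and the first of them is a face of the ball $[0,\rho]^n$. This gives the first two conditions. The third is obtained by applying Theorem~\ref{th:ou} in the box $\{t\leq1/2\}$.

Once $\kappa$ is chosen, we use $(z,t)$ as a second system of coordinates on $I^n$. Distances, segments and dyadic cubes still refer to the original coordinates.

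Let $R_\theta$ be the rotation of angle $\theta$ in the first two coordinates of $z\in\R^{n-1}$. Take a continuous function $\alpha$ equal to $2\pi/L$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Take an even continuous function $\beta$ equal to $1$ on $[-1/3,1/3]$ and to $0$ outside $[-2/5,2/5]$. Define
\[F(z,t)=\big(R_{\alpha(|z|)\beta(t)}\,z,\ t\big),\qquad J(z,t)=(R_\pi z,-t).\]
Then $F\in\Ho_c$, and its support lies in $\{|t|<1/2\}$. The map $J$ is an orientation-reversing involution of $I^n$ which commutes with $F$. It does not preserve $\lambda$, but it preserves the restriction of $\lambda$ to $\{|t|\leq1/2\}$.

For $j\in\Z/L\Z$, let $z_j=R_{2\pi j/L}(1/4,0,\dots,0)$ and $p_j=(z_j,0)$. Thus $F(p_j)=p_{j+1}$ and $J(p_j)=p_{j+L/2}$. Let $V_j\subset\{|z|<1/2\}$ be pairwise disjoint open balls of the same radius, centred at the $z_j$. Finally, set
\[U=\{t>1/4\}\cup\big(V_{L/2}\times(-1/8,1]\big),\]
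so that
\[J(U)=\{t<-1/4\}\cup\big(V_0\times[-1,1/8)\big).\]
Note that $U$ and $J(U)$ are disjoint.

\begin{definition}\label{def:thread}
A homeomorphism $f\in\Ho_c$ is \emph{threaded} for the chart $\kappa$ if there are $\Psi,b\in\Ho_c$ such that $\Psi^{-1}f\Psi=Fb$ and:
\begin{enumerate}
\item[(a)] $b$ is the identity outside $U$, and also near each $p_j$;
\item[(b)] $\Psi$ is the identity on $\{t\leq-1/8\}$, and $\Psi(J(U))\subset C_0$;
\item[(c)] the points $\Psi(p_j)$ are the centres of the $L$ cubes of $\Df_m$.
\end{enumerate}
\end{definition}

Theorem~\ref{th:main} will be deduced from the two following lemmas.

\begin{lemma}\label{lem:thread}
Let $f_1,f_2\in\Ho_c$ and $\varepsilon>0$. For every large enough $m$, there are a corner chart $\kappa$ of order $m$ and $f_1',f_2'\in\Ho_c$, both threaded for $\kappa$, such that $d(f_i,f_i')<\varepsilon$.
\end{lemma}

\begin{lemma}\label{lem:glue}
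Let $f_1',f_2'$ be threaded for the same corner chart of order $m$. Then there are $g_1,g_2\in\Ho_c$ which are conjugate by an orientation-reversing conservative homeomorphism of $I^n$, and which have the form
\[g_i=u_i\,f_i'\,\tau_i\,u_i^{-1},\]
where $\tau_i$ and $u_i$ are homeomorphisms of $I^n$ with $d(\tau_i,\Id)\leq\chi_m$ and $d(u_i,\Id)\leq2\chi_m$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:thread}]
Take $m$ so large that Theorem~\ref{th:lax} applies to $f_1$ and $f_2$ with precision $\varepsilon/2$, and that both maps send sets of diameter at most $\chi_m$ to sets of diameter less than $\varepsilon/4$. We perform the same construction on both. We write $f$ for either of them, and also for its successive perturbations.

\smallskip\noindent\emph{An equidistributed orbit.}
By Theorem~\ref{th:lax} and Lemma~\ref{lem:ext}, after a perturbation of size less than $\varepsilon/2$, the centres of the cubes of $\Df_m$ form a single periodic orbit. Denote it by $x_j=f^j(x_0)$, where $x_0$ is the centre of $C_0$.

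By Lemma~\ref{lem:modif}, there is $\tau\in\Ho_c$ with arbitrarily small support around $x_0$ which equals $f^{-L}$ near $x_0$. Replacing $f$ by $f\tau$, we may assume that $f^L=\Id$ on a small closed ball $B$ centred at $x_0$, and that $B,f(B),\dots,f^{L-1}(B)$ are pairwise disjoint.

\smallskip\noindent\emph{The corner.}
Choose $\rho<2^{-m-1}$ so small that $[0,\rho]^n$ misses the supports of the two maps obtained so far. Fix a corresponding chart $\kappa$, and replace $f$ by $fF$. Since $F$ is supported in $C_0$, the new map is at distance less than $3\varepsilon/4$ from the original one. It coincides with $F$ on $\{t\leq1/2\}$ and is unchanged elsewhere. All further perturbations will be arbitrarily small.

\smallskip\noindent\emph{An arc with disjoint iterates.}
Set
\[Z=\{t\leq1/4\},\quad \sigma_j=\{z_j\}\times[0,1/3],\quad q=(z_0,1/3),\quad \Omega_0=(-1,1)^{n-1}\times(1/4,3/4).\]
The set $Z$ is invariant, and $f(\sigma_j)=\sigma_{j+1}$. The open set $\Omega_0\subset C_0$ is connected and contains $q$ and $x_0$. Join these two points by a polygonal path $\Gamma\subset\Omega_0$, and let
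\[K=Z\cup\bigcup_j\sigma_j\cup\bigcup_jf^j(B).\]
Every point of $\Gamma\cap K$ has period exactly $L$. By Lemma~\ref{lem:short}, we may perturb $f$, without changing it on $K$, so that $\Gamma$ contains no short point.

Consider the open set of points of $\Omega_0$ which are not short, and take its connected component containing $\Gamma$. Remove from it the arcs $\sigma_j$ with $j\neq0$. The resulting open set $\Omega$ is still connected, and it contains $q$ and $x_0$. These points lie on two different orbits of period $L$, so Lemma~\ref{lem:arc} provides a path $\gamma'\subset\Omega$ between them.

The set $\gamma=\sigma_0\cup\gamma'$ is compact and connected, and it contains $p_0$ and $x_0$. For $0<j<L$ it is disjoint from $f^j(\gamma)$. Indeed, $\gamma'$ is disjoint from $f^j(\gamma')$ by construction, and both $\sigma_0$ and $\gamma'$ are disjoint from $f^{\pm j}(\sigma_0)=\sigma_{\pm j}$. Moreover $\gamma\cap Z=\{z_0\}\times[0,1/4]$.

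Hence $\gamma$ has a connected open neighbourhood $N\subset\operatorname{int}(C_0)$ such that $N\cap Z\subset V_0\times(-1/8,1/4]$ and such that the sets $N_j=f^j(N)$, for $j\in\Z$, satisfy
\begin{equation}\label{eq:N}
N_i\cap N_j=\emptyset\quad\text{whenever }0<|i-j|<L.
\end{equation}
Since $Z$ is invariant and $f=F$ on $Z$, we also have
\begin{equation}\label{eq:NZ}
N_j\cap Z\subset V_j\times(-1/8,1/4]\quad\text{for all }j\in\Z.
\end{equation}

\smallskip\noindent\emph{The conjugacy.}
Push $p_0$ to $x_0$ by a conservative homeomorphism $\Theta$ with compact support in $N$. Then $\Theta_j=f^j\Theta f^{-j}$ is supported in $N_j$ and sends $p_j$ to $x_j$. Define
\[\Psi=\prod_{j=-L/2+1}^{L/2}\Theta_j.\]
By \eqref{eq:N}, the factors have disjoint supports, so $\Psi(p_j)=x_j$ for all $j$. This is (c).

By \eqref{eq:NZ}, $\Psi$ is the identity on $\{t\leq-1/8\}$, and the only factor whose support can meet $J(U)\subset Z$ is $\Theta_0$. Thus $\Psi(J(U))\subset J(U)\cup N\subset C_0$, which gives (b).

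Next, $f^{-1}\Psi f=\prod_{j=-L/2}^{L/2-1}\Theta_j$. By \eqref{eq:N}, each $\Theta_j$ with $|j|<L/2$ commutes with all the other factors of both products. These terms therefore cancel, and we get
\[\Psi^{-1}f\Psi=f\,(f^{-1}\Psi f)^{-1}\,\Psi=f\,\Theta_{-L/2}^{-1}\,\Theta_{L/2}.\]
Let $b=F^{-1}\Psi^{-1}f\Psi$. A point outside $U$ lies in $Z$, where $f=F$. By \eqref{eq:NZ}, it lies in neither $N_{-L/2}$ nor $N_{L/2}$. So $b$ is the identity outside $U$.

In particular, $\Psi^{-1}f\Psi$ and $F$ agree near $p_j$ for each $j\neq L/2$. Both maps permute the $p_j$ cyclically, and both have an $L$-th iterate equal to the identity near these points. Hence they also agree near $p_{L/2}$. This proves (a).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:glue}]
Let $\Psi_i$ and $b_i$ be given by Definition~\ref{def:thread} for $f_i'$, and set
\[g=F\,b_1\,(Jb_2J).\]
This homeomorphism is the identity near $\partial I^n$. The maps $b_2$ and $Jb_1J$ commute, because $U\cap J(U)=\emptyset$. Hence $JgJ=F\,b_2\,(Jb_1J)$, and
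\begin{equation}\label{eq:two}
\Psi_1\,g\,\Psi_1^{-1}=f_1'\tau_1,\qquad \Psi_2\,(JgJ)\,\Psi_2^{-1}=f_2'\tau_2,
\end{equation}
where $\tau_1=\Psi_1Jb_2J\Psi_1^{-1}$ and $\tau_2=\Psi_2Jb_1J\Psi_2^{-1}$. By (a) and (b), each $\tau_i$ is the identity outside $C_0$. Thus $d(\tau_i,\Id)\leq\chi_m$.

\smallskip\noindent\emph{An invariant measure.}
Let $\nu_0$ be the measure equal to $\lambda$ on $\{t\geq0\}$ and to $J_*\lambda$ on $\{t\leq0\}$. It is good and $J$-invariant. By the third property of corner charts, it coincides with $\lambda$ on all of $\{t\geq-1/2\}$. The conservative maps $F$, $b_i$ and $\Psi_i$ are supported in this set, so they preserve $\nu_0$. Consequently $g$ preserves $\nu_0$.

Let $\nu_1$ be the probability measure proportional to $dz\,dt$ on the union of $L$ small round balls of $Q$, of equal radius, centred at the $p_j$. It is $J$-invariant. By (a), $g=F$ on these balls if the radius is small enough, so $\nu_1$ is $g$-invariant. By (c), we may also assume that $(\Psi_i)_*\nu_1$ gives mass $1/L$ to the interior of each cube of $\Df_m$.

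With $\delta=2^{-nm}$, the measure
\[\nu=(1-\delta)\,\nu_1+\delta\,\frac{\nu_0}{\nu_0(I^n)}\]
is a good probability measure, invariant under both $g$ and $J$.

\smallskip\noindent\emph{Return to the Lebesgue measure.}
Fix $i\in\{1,2\}$. Recall that $(\Psi_i)_*\nu_0=\nu_0$, and that $\nu_0=\lambda$ outside $[0,\rho]^n$. So the measure $(\Psi_i)_*\nu$ restricts to a good measure on each cube of $\Df_m$. It gives each cube a mass at least $(1-\delta)/L$, and it gives the same mass to all the cubes other than $C_0$.

Applying Theorem~\ref{th:ou} in each cube, we find a homeomorphism $v_i$ which preserves every cube and sends $(\Psi_i)_*\nu$ to a probability measure $\mu_i$ with constant density on $C_0$ and constant density on its complement. We have $\mu_i\geq(1-\delta)\lambda$, so $|\mu_i(A)-\lambda(A)|\leq\delta$ for every Borel set $A$.

The density of $\mu_i$ depends only on $\|x\|_\infty$. Therefore the radial homeomorphism of $I^n$ given by
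\[w_i(x)=\mu_i\big([0,\|x\|_\infty]^n\big)^{1/n}\,\frac{x}{\|x\|_\infty},\qquad w_i(0)=0,\]
sends $\mu_i$ to $\lambda$. It satisfies $\|w_i(x)-x\|_\infty\leq\delta^{1/n}=2^{-m}$. Thus $u_i=w_iv_i$ preserves the orientation, and
\[d(u_i,\Id)\leq2\chi_m,\qquad (u_i\Psi_i)_*\nu=\lambda.\]

Set $g_i=u_if_i'\tau_iu_i^{-1}$. By \eqref{eq:two}, these maps preserve $\lambda$ and are the identity near the boundary. They are conjugate by
\[k=(u_2\Psi_2)\,J\,(u_1\Psi_1)^{-1}.\]
This homeomorphism reverses the orientation, and it preserves $\lambda$ because $J$ preserves $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\mathcal U,\mathcal V\subset\Ho$ be nonempty open sets, and let $\iota$ be a reflection of the cube. Choose $f_1\in\mathcal U\cap\Ho_c$ and $f_2\in\iota\mathcal V\iota\cap\Ho_c$, and let $\omega$ be a common modulus of continuity for them. Lemmas~\ref{lem:thread} and~\ref{lem:glue} give $g_1,g_2\in\Ho_c$ with
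\[d(g_i,f_i)\leq2\chi_m+\varepsilon+\omega(\chi_m)+\omega(2\chi_m).\]
For $\varepsilon$ small and $m$ large, we get $g_1\in\mathcal U$ and $\iota g_2\iota\in\mathcal V$. These two maps are conjugate by $\iota k$, which is conservative and preserves the orientation.

It remains to make the conjugacy fix the boundary. Take a box $K\subset\operatorname{int}(I^n)$ containing the support of $g_1$. By Lemma~\ref{lem:modif}, there is $h\in\Ho_c$ equal to $\iota k$ on $K$. Then $hg_1h^{-1}=\iota g_2\iota\in\mathcal V$.
\end{proof}

\section{Closed manifolds}

A Riemannian volume is a multiple of the Lebesgue measure in suitable local charts. We apply Lemma~\ref{lem:modif} in such charts.

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
For $n=1$ the group is the circle, which is abelian. The case $n=2$ is settled in \cite{sey}. Suppose that $n\geq3$ is odd. The antipodal map belongs to $\Ho_+(\Sp^n)$, and no map close to it has a fixed point. On the other hand, Lemma~\ref{lem:modif} gives an element of $\Ho_+(\Sp^n)$ which is a linear saddle in some chart. Its fixed point has nonzero index, so every map close to it has a fixed point. No conjugacy class meets both neighbourhoods.

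Now let $n\geq4$ be even. Let $\Phi:I^n\to\Sp^n$ collapse $\partial I^n$ to a point $\infty$ and be a homeomorphism from the interior onto $\Sp^n\setminus\{\infty\}$. By Theorem~\ref{th:ou}, we can arrange that $\Phi_*\lambda$ is the normalised volume. Then $\Phi$ induces a continuous homomorphism $\Phi_*:\Ho\to\Ho_+(\Sp^n)$. Let $f_0\in\Ho$ have a dense conjugacy class. The closure of the conjugacy class of $\Phi_*f_0$ is invariant under conjugation and contains $\Phi_*\Ho$.

By Lefschetz's theorem, any $f\in\Ho_+(\Sp^n)$ has a fixed point. After conjugating by a rotation, we may assume that this point is $\infty$. By Lemma~\ref{lem:modif}, $f$ is then a limit of conservative homeomorphisms equal to the identity near $\infty$, and these belong to $\Phi_*\Ho$. So the conjugacy class of $\Phi_*f_0$ is dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pi1}]
Every $f\in\Ho_0(M)$ has a lift $\tilde f$ to the universal cover $\widetilde M$ which commutes with the deck transformations, and which is therefore at bounded distance from the identity. Set
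\[s(f)=\limsup_{k\to\infty}\frac1k\sup_{x,y\in\widetilde M}\Big(\dist\big(\tilde f^k(x),\tilde f^k(y)\big)-\dist(x,y)\Big).\]
This number does not depend on the lift. It is invariant under conjugation in $\Ho_0(M)$, since the conjugating map also has a lift at bounded distance from the identity. For $f$ close to $\Id$, we have $s(f)\leq2d(f,\Id)$. It thus suffices to find a nonempty open set on which $s$ is bounded below by a positive constant. We follow the construction of \cite{gl}.

Let $\Sigma$ be a finite symmetric generating set of $\pi_1(M)$ which contains the identity. Fix a chart $(-2,2)^n$ in which the volume is a multiple of $\lambda$. Fix also one lift of this chart, whose points and subsets we mark with a tilde. For $\gamma\in\Sigma$, choose points
\[p_\gamma\in\{0\}\times(-1,1),\qquad q_\gamma\in(-1,1)^{n-1}\times\{0\},\]
all distinct. Pushing the $p_\gamma$ one after another along suitable paths, we obtain $g_0\in\Ho_0(M)$ with a lift, commuting with the deck transformations, which sends $\tilde p_\gamma$ to $\gamma\tilde q_\gamma$. By Lemma~\ref{lem:modif}, we may assume that near $p_\gamma$ the map $g_0$ is a translation, possibly composed with a reflection in the first coordinate.

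For small $a>0$, consider the flat box and the thin box
\[S=[-1,1]^{n-1}\times[-a^{n-1},a^{n-1}],\qquad T=[-a,a]^{n-1}\times[-1,1].\]
They have the same volume. By Lemma~\ref{lem:modif}, the diagonal linear map from $S$ onto $T$ with positive entries extends to some $\varphi\in\Ho_0(M)$ supported in the chart. Set
\[g=g_0\varphi,\qquad S_\gamma=\varphi^{-1}\big(p_\gamma+[-a,a]^{n-1}\times[-2a^{n-1},2a^{n-1}]\big).\]
If $a$ is small enough, $S_\gamma$ is a horizontal slice of $S$, so every crossing of $S$ contains a crossing of $S_\gamma$. Moreover, $\tilde g$ stretches $\widetilde S_\gamma$ across $\gamma\widetilde S$, in the sense of Definition~\ref{def:markov}. The same is true for the nearby lift of any $g'$ in a neighbourhood $\mathcal W$ of $g$.

By induction on $k$, for all $g'\in\mathcal W$ and all $\gamma_1,\dots,\gamma_k\in\Sigma$, the set $\tilde g'^{\,k}(\widetilde S)$ contains a crossing of $\gamma_1\cdots\gamma_k\widetilde S$. Since $\pi_1(M)$ is infinite, it has an element $\eta_k$ of word length exactly $k$. So $\tilde g'^{\,k}(\widetilde S)$ meets both $\widetilde S$ and $\eta_k\widetilde S$. By the \v Svarc--Milnor lemma, the distance between these two sets is at least $ck-C$, for some constants $c>0$ and $C$. Hence $s\geq c$ on $\mathcal W$.
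\end{proof}

\section{Remarks}

We end with some complements and questions.
\begin{itemize}
\item The assumption $n\geq3$ is essential in Lemma~\ref{lem:arc}. On a surface, the iterates of an arc joining two periodic orbits may be forced to cross each other. The results of \cite{epp,sey} show that no other argument can avoid this difficulty.
\item The proof of Corollary~\ref{cor:sphere} uses the parity of $n$ only to find a fixed point. For every $n\geq3$, it gives a conjugacy class which is dense in the closed set of elements of $\Ho_+(\Sp^n)$ having a fixed point.
\item Let $M$ be any compact connected manifold of dimension $n\geq3$, with a good probability measure $\mu$. The Oxtoby--Ulam--Brown map $I^n\to M$ (see \cite[Theorem 2.4]{gl}) induces a continuous injective homomorphism from $\Ho$ to the group of $\mu$-preserving homeomorphisms of $M$. By Theorem~\ref{th:main}, every continuous conjugacy-invariant function on the latter group is constant on the image of $\Ho$. In particular, this group carries no continuous conjugation-invariant norm.
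\item We do not know whether $\Ho_0(M)$ has the Rokhlin property for simply connected manifolds such as $\Sp^2\times\Sp^2$ or $\mathbb{CP}^2$. Nor do we know whether the action of $\Ho$ on $\Ho\times\Ho$ by simultaneous conjugation has a dense orbit. The cancellation in Lemma~\ref{lem:thread} uses the fact that the orbit of a single map becomes a path once one edge is removed.
\end{itemize}

\end{document}
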